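\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[2d ideal MHD equations]{H\"older continuous weak solutions of the 2d ideal MHD equations with non-vanishing magnetic field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct H\"older continuous periodic weak solutions of the 2d ideal MHD equations whose magnetic field vanishes nowhere and whose energy and cross helicity are prescribed. Given $\alpha<\frac1{14}$, smooth $e_\pm:[0,1]\to(0,\infty)$ and a large constant $B_0$, we find a solution $v,B\in C^\alpha([0,1]\times\T^2)$ with mean field $B_0e_1$ such that $B_1\ge B_0/2$ and
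\[
\fint_{\T^2}|v\pm(B-B_0e_1)|^2\,dx=e_\pm(t),\qquad t\in[0,1].
\]
We also prove that $C^\alpha$ solutions with $\alpha>\frac14$ conserve energy and cross helicity locally wherever $B\neq0$. Hence Onsager's exponent $\frac13$, which is sharp in three dimensions, is not the threshold for planar solutions without magnetic nulls.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the 2d ideal magnetohydrodynamic (MHD) equations
\begin{equation}\label{mhd}
\begin{cases}
\partial_tv+\dv(v\otimes v-B\otimes B)+\nabla p=0,\\
\partial_tB+\dv(B\otimes v-v\otimes B)=0,\\
\dv v=\dv B=0,
\end{cases}
\qquad\text{in }[0,1]\times\T^2,
\end{equation}
where $\T=\R/2\pi\Z$ and the divergence of a matrix is taken row by row. The unknowns are the velocity $v$, the magnetic field $B$ and the total pressure $p$. The system describes a perfectly conducting inviscid fluid and is a standard model of plasma turbulence (see \cite{Bi}). By a weak solution we mean a continuous triple $(v,B,p)$ which satisfies \eqref{mhd} in distributions. In terms of the Els\"asser fields $z^\pm=v\pm B$, the system reads
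\[
\partial_tz^\pm+\dv(z^\pm\otimes z^\mp)+\nabla p=0,\qquad \dv z^\pm=0 .
\]
Smooth solutions conserve $\int|z^\pm|^2$. Equivalently, they conserve the energy $\int(|v|^2+|B|^2)$ and the cross helicity $\int v\cdot B$.

When $B=0$ we have the Euler equations, for which Onsager predicted that
\begin{enumerate}
\item every $C^\alpha$ solution with $\alpha>\frac13$ conserves energy;
\item for each $\alpha<\frac13$ some $C^\alpha$ solution does not.
\end{enumerate}
Constantin, E and Titi \cite{CET} proved (1). Using the convex integration method of De Lellis and Sz\'ekelyhidi \cite{DS}, Isett \cite{Is} proved (2) in three dimensions (see also \cite{BDSV}), and Giri and Radu \cite{GR} proved it in two.

Statement (1) was extended to ideal MHD by Caflisch, Klapper and Steele \cite{CKS}. In three dimensions, non-conservative solutions were found in \cite{BLN,BBV,FLS,MNY}. H\"older continuous ones with nonzero magnetic helicity were obtained by Enciso, Pe\~nafiel-Tom\'as and Peralta-Salas \cite{EPP}. Recently Giardi and Sz\'ekelyhidi constructed non-conservative solutions for every exponent below $\frac15$ \cite{GS1}, and then below $\frac13$ \cite{GS2}.

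The planar system is more rigid. Here $B=\nabla^\perp A$, where $\nabla^\perp=(-\partial_2,\partial_1)$, and the induction equation becomes the scalar equation
\begin{equation}\label{transport}
\partial_tA+v\cdot\nabla A=0 .
\end{equation}
Faraco, Lindberg and Sz\'ekelyhidi \cite{FL,FLS} showed that the $\Lambda$-convex hull of the system has empty interior, and that no solution with nontrivial magnetic field is compactly supported in time. Moreover, the three-dimensional constructions use the directions transverse to $B$, and in the plane only one such direction is left. To our knowledge it has been open whether a continuous solution of \eqref{mhd} with non-vanishing magnetic field can dissipate energy, and whether $\frac13$ is the threshold for such solutions. We show that the first answer is yes and the second is no.

Our starting point is the work of Luo, Tao and Zhang \cite{LTZ} on the 2d Boussinesq equations. They relax only the momentum equation. At each stage the scalar equation is solved exactly with the new velocity, and the reaction of the scalar goes into the Reynolds stress. This suits \eqref{transport}: the product $v\cdot\nabla A$ is weakly continuous, so oscillations could not cancel an error in that equation. (The induction equation is also kept exact in \cite{EPP,GS1,GS2}.) The new difficulty is that there is no diffusion, so the reaction, which is the Lorentz force, is as large as the inertia. We obtain the following result.

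\begin{theorem}\label{t:main}
For each $\alpha\in(0,\frac1{14})$ there is a constant $C_\alpha$ with the following property. Let $e_\pm:[0,1]\to(0,\infty)$ be smooth and let $B_0\ge C_\alpha\max(e_++e_-)^{1/2}$. Then \eqref{mhd} has a weak solution $(v,B,p)\in C^\alpha([0,1]\times\T^2)$ such that
\[
\fint_{\T^2}v=0,\qquad\fint_{\T^2}B=B_0e_1,\qquad |v|+|B-B_0e_1|\le\frac{B_0}2,
\]
and
\begin{equation}\label{energies}
\fint_{\T^2}|v\pm(B-B_0e_1)|^2\,dx=e_\pm(t),\qquad t\in[0,1].
\end{equation}
The flux function $A$ is of class $C^{1,\alpha}$ and solves \eqref{transport} pointwise.

Furthermore, let $e^s_\pm$, $s\in[0,1]$, be a smooth family of such profiles which is independent of $s$ on an interval $[0,t_*]$ with $t_*>0$. Then the corresponding solutions can be chosen independent of $s$ on $[0,t_*]$.
\end{theorem}

The coordinates used in the construction also lead to a conservation law below $\frac13$.

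\begin{theorem}\label{t:rigid}
Let $(v,B,p)$ be a weak solution of \eqref{mhd} with $v,B\in C^\alpha([0,1]\times\T^2)$ for some $\alpha>\frac14$. Then
\begin{equation}\label{local}
\partial_t\frac{|z^\pm|^2}2+\dv\Big(\frac{|z^\pm|^2}2z^\mp+pz^\pm\Big)=0
\end{equation}
in distributions on the open set $\{B\ne0,\ 0<t<1\}$. In particular, if $B$ has no zeros, then the energy and the cross helicity are constant.
\end{theorem}

\begin{remark}
The identities \eqref{energies} say that $\fint(|v|^2+|B|^2)=B_0^2+\frac12(e_++e_-)$ and $\fint v\cdot B=\frac14(e_+-e_-)$. So there are H\"older continuous initial data, with non-vanishing magnetic field, which have uncountably many H\"older continuous solutions of strictly decreasing energy. We do not claim a local energy inequality.
\end{remark}

\begin{remark}
Both the dimension and the condition $B\neq0$ are needed in Theorem \ref{t:rigid}. The flows of \cite{GR} solve \eqref{mhd} with $B=0$, and they solve the 3d system with $B=e_3$. The exponent $\frac14$ corresponds to the Iroshnikov--Kraichnan spectrum $k^{-3/2}$ \cite{Ir,Kr}. Our theorems place the threshold for non-vanishing planar fields in $[\frac1{14},\frac14]$. We do not determine its exact value.
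\end{remark}

\section{Proof of Theorem \ref{t:main} and plan of the paper}

We use $y=-A$ as a coordinate, as in the von Mises transformation. Let $Y,\Psi$ be $C^1$ functions of $(t,x,y)$, defined on a box or on $\R^3$, with
\begin{equation}\label{compat}
Y_y>0,\qquad \Psi_x=Y_t .
\end{equation}
Throughout the paper we write
\begin{equation}\label{vars}
\tau=\Psi_t,\quad n=\Psi_x=Y_t,\quad\kappa=Y_x,\quad m=-\Psi_y,\quad h=1+\eta=Y_y .
\end{equation}
At the physical point $(t,x_1,x_2)=(t,x,Y(t,x,y))$ we set
\begin{equation}\label{vB}
v=\Big(\frac mh,\ n+\frac{m\kappa}h\Big),\qquad B=\Big(\frac1h,\ \frac\kappa h\Big).
\end{equation}
For $U=(\tau,n,\kappa,m,\eta,p,\gamma)$ define
\begin{gather*}
F(U)=\begin{pmatrix}\gamma+p+\eta p&-\tau-\kappa p\\ \tau-\kappa+\tau\eta+2mn+\gamma\kappa&\ p+n^2-\tau\kappa\end{pmatrix},\qquad g(U)=\frac{\eta+m^2}{1+\eta},\\
W_\pm(U)=\frac{(m\mp\eta)^2}{1+\eta}+(1+\eta)\Big(n+\frac{(m\pm1)\kappa}{1+\eta}\Big)^2 .
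\end{gather*}

\begin{lemma}\label{l:flux}
Let $\psi$ and $A$ be the functions $\Psi$ and $-y$ written in the physical variables. Then $v=\nabla^\perp\psi$, $B=\nabla^\perp A$, and \eqref{transport} holds. Hence so do the last two lines of \eqref{mhd}. For continuous $p$, the first line of \eqref{mhd} is equivalent to
\begin{equation}\label{divF}
\dv_{x,y}F(U)=0,\qquad\text{where }\gamma=g(U).
\end{equation}
Moreover, $W_\pm(U)=h\,|v\pm(B-e_1)|^2$.
\end{lemma}

In Sections 2--7, divergences and spatial means of functions of $(t,x,y)$ are taken in $(x,y)\in\T^2$. We solve \eqref{compat}, and with it the scalar equation \eqref{transport}, by means of a potential $\theta$:
\[
Y=y+\theta_x,\qquad\Psi=\theta_t,\qquad (\tau,n,\kappa,m,\eta)=\mathcal D\theta:=(\theta_{tt},\theta_{tx},\theta_{xx},-\theta_{ty},\theta_{xy}).
\]

\begin{definition}
Let $\theta,p$ be real functions and $R$ a real $2\times2$ matrix field on $\R\times\T^2$, with $\theta$ smooth and $|\theta_{xy}|<1$. We call $(\theta,p,R)$ a solution of the MHD--Reynolds system if
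\begin{equation}\label{reynolds}
\dv F(U)=\dv R,\qquad U=(\mathcal D\theta,p,\gamma),\qquad\gamma=g(U).
\end{equation}
\end{definition}

Fix $\beta\in(0,\frac1{14})$ and an integer $M$ with $14\beta+7/M<1$. For a large $a\in4\mathbb N$ put
\[
N=2M,\qquad\lambda_q=a^{M2^q},\qquad\delta_q=\lambda_q^{-\beta}.
\]
For $\Lambda\ge1$ and $f=\sum_{k\in\Z^2}f_k(t)e^{ik\cdot(x,y)}$ we define
\[
|f_k|_\Lambda=\sum_{i=0}^N\frac{\sup_t|\partial_t^if_k|}{i!\,\Lambda^i},\qquad\|f\|_\Lambda=\sum_ke^{|k|/\Lambda}|f_k|_\Lambda .
\]
In Sections 2--7, $|k|$ is the $\ell^1$ norm, and norms of vectors and matrices are sums over components. The norm $\|\cdot\|_\Lambda$ is submultiplicative and decreases with $\Lambda$. It defines a Banach algebra $\mathcal A_\Lambda$, and
\begin{equation}\label{holder}
\|f\|_{C^\alpha(\R\times\T^2)}\le C\Lambda^\alpha\|f\|_\Lambda,\qquad0\le\alpha\le1 .
\end{equation}

\begin{proposition}\label{p:main}
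There are constants $\eps\in(0,\frac1{100})$ and $C_0$, depending only on $\beta$, with the following property. Let $e_\pm$ be smooth functions on $\R$ with bounded derivatives, $\inf e_\pm>0$ and $\sup e_\pm\le(\eps/100)^2$. Let $a$ be large in terms of $\beta$, $\inf e_\pm$ and $\|e_\pm\|_{C^{N+2}}$. Then there are solutions $(\theta_q,p_q,R_q)$, $q\ge0$, of \eqref{reynolds} such that
\begin{align}
&\|U_q\|_{\lambda_q}\le\eps,\label{i1}\\
&\|R_q\|_{\lambda_q}\le\eps^3\delta_{q+1}^4,\label{i2}\\
&\Big\|e_\pm-8\delta_{q+1}^2-\fint W_\pm(U_q)\Big\|_{\lambda_q}\le\eps\delta_{q+1}^2,\label{i3}\\
&\|U_{q+1}-U_q\|_{\lambda_{q+1}}+\|\theta_{q+1}-\theta_q\|_{C^1}\le C_0\delta_{q+1}.\label{i4}
\end{align}
For fixed $a$ and any $t_*$, the restriction of $(\theta_q,p_q,R_q)$ to $\{t\le t_*\}$ depends only on the restriction of $e_\pm$ to $\{t\le t_*\}$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{t:main}]
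Choose $\beta\in(\alpha,\frac1{14})$ and $C_\alpha=200/\eps$. The system is invariant under
\[
(v,B,p)\mapsto(B_0v,B_0B,B_0^2p)(B_0t,x).
\]
It is therefore enough to treat the mean field $e_1$ and the profiles $B_0^{-2}e_\pm(t/B_0)$ on $[0,B_0]$. Extend these profiles to $\R$ so that Proposition \ref{p:main} applies.

By \eqref{holder} and \eqref{i4}, $\theta_q\to\theta$ in $C^1$ and $U_q\to U=(\mathcal D\theta,p,\gamma)$ in $C^\alpha$. By \eqref{i1}--\eqref{i3}, the limit satisfies $|U|\le\eps$, \eqref{divF} and $\fint W_\pm(U)=e_\pm$. The functions $Y=y+\theta_x$ and $\Psi=\theta_t$ are of class $C^{1,\alpha}$, and $Y_y\ge\frac12$. So $(t,x,y)\mapsto(t,x,Y)$ is a $C^{1,\alpha}$ diffeomorphism of $\R\times\T^2$ with Jacobian $h$. Lemma \ref{l:flux} gives a $C^\alpha$ solution which satisfies \eqref{energies}. The pointwise bound follows from $|U|\le\eps$. The means of $v$ and $B$ are as claimed because $\psi$ and $A+x_2$ are periodic.

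For a family $e^s_\pm$, choose extensions which obey uniform bounds and are independent of $s$ for $t\le0$. One value of $a$ then serves for all $s$, and we apply the last assertion of the proposition.
\end{proof}

\subsection{Outline of the proof of Proposition \ref{p:main}}
Each stage has two steps. In the first we drop the relation $\gamma=g(U)$, which amounts to allowing an arbitrary tension along the field lines. A wave oblique to the field, of amplitude about $\delta_{q+1}^2$ and frequency slightly above $\lambda_q$, then cancels $R_q$. In the second step we restore the relation by adding three waves of amplitude $\delta_{q+1}$, whose wave vectors are almost orthogonal to the field. They leave a stress of size about $\delta_{q+1}\lambda_q/\lambda_{q+1}$, which is below $\delta_{q+2}^4$ when $\beta<\frac1{14}$. In both steps the amplitudes are found by iteration, which makes all other errors negligible. This device goes back to K\"all\'en \cite{Ka}.

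Section 3 contains the tools. Section 4 constructs the perturbation, Sections 5 and 6 estimate it, and Section 7 completes the proof of the proposition. Theorem \ref{t:rigid} is proved in Section 8, using two estimates from the appendices.

\section{Some preliminaries}

In Sections 3--7, $C$ depends only on $\beta$, and $O_\Lambda(s)$ denotes a term of norm $\|\cdot\|_\Lambda$ at most $Cs$.

\subsection{Flux coordinates}
\begin{proof}[Proof of Lemma \ref{l:flux}]
The physical derivatives $\partial_t,\partial_1,\partial_2$ become $\partial_t-\frac nh\partial_y$, $\partial_x-\frac\kappa h\partial_y$, $\frac1h\partial_y$. Applying them to $\Psi$ and $-y$ gives the first assertion. The induction equation is $\nabla^\perp$ of \eqref{transport}.

Changing variables in the weak formulation, we see that a conservation law $\partial_tf_0+\partial_1f_1+\partial_2f_2=0$ with continuous $f_i$ is equivalent to
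\[
\partial_t(hf_0)+\partial_x(hf_1)+\partial_y(f_2-nf_0-\kappa f_1)=0 .
\]
Since $(m^2-1)/h=\gamma-1$, the two momentum equations become
\begin{align}
&\partial_tm+\partial_x(\gamma+hp)-\partial_y(\kappa p)=0,\nonumber\\
&\partial_t(hn+m\kappa)+\partial_x\big(mn+(\gamma-1)\kappa\big)+\partial_yp=0.\label{vertical}
\end{align}
Now $\partial_tm=-\partial_y\tau$. Also, the distributional identity $d(d\Psi\wedge dY)=0$ reads
\[
\partial_t(hn+m\kappa)=\partial_x(\tau h+mn)+\partial_y(n^2-\tau\kappa).
\]
Substitution gives \eqref{divF}. The formula for $W_\pm$ follows from \eqref{vB}.
\end{proof}

\subsection{Profiles and plane waves}
A \emph{profile} is a function $f=\sum f_{k,j}(t)e^{ik\cdot(x,y)+ij\cdot\zeta}$ which depends also on a fast variable $\zeta\in\T^d$. The norm
\[
\|f\|_\Lambda=\sum_{k,j}e^{|k|/\Lambda+|j|}|f_{k,j}|_\Lambda
\]
defines a Banach algebra containing $\mathcal A_\Lambda$. We write $\langle f\rangle$ for the mean in $\zeta$, and $\tilde f=f-\langle f\rangle$. Given $\Omega_1,\dots,\Omega_d\in\Z^3$, let $f^\sharp$ be the result of substituting $\zeta_i=\Omega_i\cdot(t,x,y)$.

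Fix a real $\chi\in C_c^\infty(0,1)$ with $\int\chi=1$ and $\int s^i\chi(s)\,ds=0$ for $1\le i\le N$. For $L\ge2$ and $f\in\mathcal A_\Lambda$ put
\[
Jf=\sum_{|k|\le L\Lambda}e^{ik\cdot(x,y)}\int\chi(s)f_k\Big(t-\frac s{L\Lambda}\Big)ds .
\]
Note that $Jf(t)$ depends only on the values of $f$ at earlier times.

\begin{lemma}\label{l:profile}
Let $\Lambda'\ge L\Lambda$ and $\Lambda'\ge2\max_i|\Omega_i|$.
\begin{enumerate}
\item Every profile satisfies $\|f^\sharp\|_{\Lambda'}\le\|f\|_\Lambda$. If $f_{k,j}=0$ whenever $|k|\le L\Lambda$ and $|j|<L$, then $\|f^\sharp\|_{\Lambda'}\le CL^{-N}\|f\|_\Lambda$.
\item For $f\in\mathcal A_\Lambda$ we have $\|\nabla_{t,x,y}^iJf\|_\Lambda\le C(L\Lambda)^i\|f\|_\Lambda$ for $i\le2$, and $\|f-Jf\|_{\Lambda'}\le CL^{-N}\|f\|_\Lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $|e^{i\omega t}|_{\Lambda'}\le e^{|\omega|/\Lambda'}$. So the mode $(k,j)$ contributes at most $e^{(|k|/\Lambda+|j|)/2}|f_{k,j}|_\Lambda$ to $\|f^\sharp\|_{\Lambda'}$. Since $e^{-L/2}\le CL^{-N}$, this proves (1).

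The first bound in (2) follows by putting the time derivatives on $\chi$. In the second, the modes $|k|>L\Lambda$ are covered by (1). For the other modes and $i\le N$, Taylor's formula bounds the $i$th derivative of $(f-Jf)_k$ by $C(L\Lambda)^{i-N}\Lambda^N|f_k|_\Lambda\le C(\Lambda')^iL^{-N}|f_k|_\Lambda$.
\end{proof}

For $\Omega=(\Omega^t,\Omega^x,\Omega^y)\in\Z^3$, $b\in\mathcal A_\Lambda$ and $i,l\in\{t,x,y\}$, define the profiles
\begin{gather*}
H_{il}=\Omega^i\Omega^lb\cos\zeta+(\Omega^i\partial_lJb+\Omega^l\partial_iJb)\sin\zeta-(\partial_i\partial_lJb)\cos\zeta,\\
\mathcal V_\Omega[b]=(H_{tt},H_{tx},H_{xx},-H_{ty},H_{xy}).
\end{gather*}
They are linear in $b$ and have zero mean in $\zeta$. If $b$ is replaced by $Jb$ in the first term, then $H_{il}^\sharp$ becomes $\partial_i\partial_l(-Jb\,\cos\zeta)^\sharp$. Hence
\begin{equation}\label{wave}
\mathcal D(-Jb\,\cos\zeta)^\sharp=\mathcal V_\Omega[b]^\sharp+O_{\Lambda'}\big((|\Omega^t|+|\Omega^x|)\,|\Omega|\,L^{-N}\|b\|_\Lambda\big).
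\end{equation}

\subsection{Anti-divergence operator}
As in \cite{LTZ}, let $\mathcal Rw=\nabla u+(\nabla u)^T-(\dv u)\mathrm{Id}$, where $\triangle u=w-\fint w$. This matrix is symmetric, and $\dv\mathcal Rw=w-\fint w$. For a matrix field $E$ with symmetric part $E^{s}$, put
\[
\mathcal SE=E^s+\mathcal R\dv(E-E^s).
\]
Then $\mathcal SE$ is symmetric, $\dv\mathcal SE=\dv E$, and $\mathcal S$ fixes symmetric fields. Since $\mathcal S$ is a bounded Fourier multiplier in $(x,y)$, it is bounded on $\mathcal A_\Lambda$ uniformly in $\Lambda$.

\subsection{Fixed point lemma}

\begin{lemma}\label{l:fixed}
For every $K\ge1$ there is $\sigma(K)>0$ with the following property. Let $\mathcal N_0,\mathcal N$ be holomorphic maps between complex Banach spaces, defined on the unit ball about $X_0$. Assume that $\|\mathcal N_0\|\le K$ and $\|\mathcal N-\mathcal N_0\|\le\sigma(K)$ on this ball. Assume also that $\mathcal N_0(X_0)=0$ and that $D\mathcal N_0(X_0)$ has an inverse $T$ with $\|T\|\le K$. Then the iteration $X\mapsto X-T\mathcal N(X)$, started at $X_0$, converges to a zero of $\mathcal N$ in the ball.
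\end{lemma}

\begin{proof}
By Cauchy's estimates, the derivative of the iterated map has norm at most $CK(K\rho+\sigma)$ on the ball of radius $\rho\le\frac14$. The map moves $X_0$ by at most $K\sigma$. Choose first $\rho$ and then $\sigma$ so that these two numbers are at most $\frac12$ and $\frac\rho2$. Then the contraction principle applies.
\end{proof}

\section{Construction of $(\theta_{q+1},p_{q+1})$}

\subsection{Conditions on the parameters}
Assume that $(\theta_q,p_q,R_q)$ solves \eqref{reynolds} and satisfies \eqref{i1}--\eqref{i3}. Put $\delta=\delta_{q+1}$, $r=\eps\delta^2$, and define the integers
\[
L=a^{2^q},\quad\omega=L^2\lambda_q,\quad\lambda_*=4\omega,\quad\mu=L^2\lambda_*,\quad\nu=\frac{\lambda_{q+1}}{4L^2}.
\]
Note that $\lambda_q=L^M$ and $M\ge8$. For large $a$ we therefore have
\begin{equation}\label{param}
\delta\le\eps,\qquad\frac1L\le\eps,\qquad\frac\mu\nu=16L^{6-M}\le\frac1L .
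\end{equation}
The constants below do not depend on $\eps$, $a$ or $q$. The functions $F,g,W_\pm$ are polynomials in $U$ and $(1+\eta)^{-1}$. On the ball of radius $\frac12$ in each of our algebras they are thus holomorphic, with derivatives of order at most three bounded by $C$.

\subsection{The oblique wave}\label{s:oblique}
Here $d=1$, $\Omega=(0,\omega,\omega)$, $\Lambda=\lambda_q$ and $\Lambda'=\lambda_*$. The unknown is $X=(b,P,\Gamma,\bar P,\bar\Gamma)$, where $b,\bar P,\bar\Gamma\in\mathcal A_\Lambda$ and $P,\Gamma$ are profiles with zero mean in $\zeta$. It ranges over the unit ball about $X_0=(1,\cos\zeta,-\cos\zeta,0,0)$. Set
\begin{gather*}
U'=\big(r\omega^{-2}\mathcal V_\Omega[b],\ rP+r^2\bar P,\ r\Gamma+r^2\bar\Gamma\big),\\
\Phi=F(U_q+U')-F(U_q)+R_q .
\end{gather*}
By Lemma \ref{l:profile} and \eqref{param},
\[
r^{-1}U'=(0,0,b\cos\zeta,0,b\cos\zeta,P,\Gamma)+O_\Lambda(\eps),\qquad\langle U'\rangle=r^2(0,\dots,0,\bar P,\bar\Gamma).
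\]
Write $F(U)=F_1(U)+F_2(U,U)$, with $F_1$ linear and $F_2$ symmetric bilinear. Then
\[
\Phi=R_q+F_1(U')+2F_2(U_q,U')+F_2(U',U').
\]
Here $U_q=O_\Lambda(\eps)$ and $R_q=O_\Lambda(\eps r^2)$ do not depend on $\zeta$. In particular $\langle F_2(U_q,U')\rangle=O_\Lambda(\eps r^2)$. It follows that
\begin{gather*}
r^{-1}\tilde\Phi=\begin{pmatrix}\Gamma+P&0\\-b\cos\zeta&P\end{pmatrix}+O_\Lambda(\eps),\qquad r^{-2}\langle\Phi\rangle=\Sigma(X)+O_\Lambda(\eps),\\
\Sigma(X):=\begin{pmatrix}\bar\Gamma+\bar P+b\langle P\cos\zeta\rangle&-b\langle P\cos\zeta\rangle\\ b\langle\Gamma\cos\zeta\rangle&\bar P\end{pmatrix}.
\end{gather*}

Let $\mathcal M$ multiply the mode $(k,j)$, $j\ne0$, by $(j\omega+k_2)/(j\omega+k_1)$ if $|k|\le L\Lambda$, and by $1$ otherwise. Then $\|\mathcal M-1\|\le2/L$. Define
\begin{align*}
\mathcal N(X)&=\Big(\frac{\tilde\Phi_{11}+\mathcal M\tilde\Phi_{12}}r,\ \frac{\tilde\Phi_{21}+\mathcal M\tilde\Phi_{22}}r,\ \frac{\mathcal S\langle\Phi\rangle}{r^2}-\Sigma(X_0)\Big),\\
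\mathcal N_0(X)&=\big(\Gamma+P,\ P-b\cos\zeta,\ \mathcal S\Sigma(X)-\Sigma(X_0)\big).
\end{align*}
The first two components are profiles with zero mean in $\zeta$, and the third is a symmetric matrix field. We have shown that $\|\mathcal N-\mathcal N_0\|\le C\eps$.

To invert $D\mathcal N_0(X_0)$, take $\Gamma+P$ and $P-b\cos\zeta$ as unknowns in place of $\Gamma$ and $P$. When they vanish,
\[
\mathcal S\Sigma(X)=\Sigma(X)=\begin{pmatrix}\bar\Gamma+\bar P+b^2/2&-b^2/2\\-b^2/2&\bar P\end{pmatrix}.
\]
The derivative of this matrix in $(b,\bar P,\bar\Gamma)$ at $b=1$ is a constant isomorphism onto the symmetric matrices. So $\mathcal N_0(X_0)=0$, and $D\mathcal N_0(X_0)$ is block triangular with inverse bounded by $C$. For small $\eps$, Lemma \ref{l:fixed} gives a zero $X$ of $\mathcal N$. It is real, because the iteration preserves real functions.

We define $\theta_*=\theta_q-r\omega^{-2}(Jb\,\cos\zeta)^\sharp$. Let $(p_*,\gamma_*)$ be the last two components of $U_q+(U')^\sharp$, and put $U_*=(\mathcal D\theta_*,p_*,\gamma_*)$. By \eqref{wave},
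\begin{equation}\label{Ustar}
U_*=U_q+(U')^\sharp+O_{\lambda_*}(rL^{-N}),\qquad\|U_*-U_q\|_{\lambda_*}\le C\eps\delta^2 .
\end{equation}
Therefore $F(U_*)=F(U_q)-R_q+\Phi^\sharp+O_{\lambda_*}(L^{-N})$. The field $F(U_q)-R_q$ is divergence free. So is $\langle\Phi\rangle$, because $\mathcal S\langle\Phi\rangle$ is constant. By the choice of $\mathcal M$, so is the contribution to $\tilde\Phi^\sharp$ of the modes with $|k|\le L\Lambda$. Lemma \ref{l:profile} bounds the remaining modes. This defines $R_*$ with
\begin{equation}\label{Rstar}
\dv F(U_*)=\dv R_*,\qquad\|R_*\|_{\lambda_*}\le CL^{-N}.
\end{equation}
From $\gamma_q=g(U_q)$, \eqref{i3} and \eqref{Ustar} we also get
\begin{equation}\label{defect}
\|g(U_*)-\gamma_*\|_{\lambda_*}+\Big\|e_\pm-8\delta^2-\fint W_\pm(U_*)\Big\|_{\lambda_*}\le C\eps\delta^2 .
\end{equation}

\subsection{The field-aligned waves}\label{s:aligned}
Now $d=3$, $\Lambda=\lambda_*$ and $\Lambda'=\lambda_{q+1}$, and $J$ is defined with this $\Lambda$. We take
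\[
\Omega_i=(\mu l_i^t,\mu l_i^x,\nu_i),\quad\nu_i=L^{i-1}\nu,\quad l_1=(1,0),\ \ l_2=(1,2),\ \ l_3=(-1,2).
\]
Since $|\Omega_i|\le3\mu+L^2\nu\le\lambda_{q+1}/2$, Lemma \ref{l:profile} applies. The unknown is $X=(b_1,b_2,b_3)\in\mathcal A_\Lambda^3$, where $b_2$ and $b_3$ depend only on $t$. It ranges over the unit ball about $X_0=(\sqrt6,1,1)$. Set
\[
V=(V_\tau,V_n,V_\kappa,V_m,V_\eta,0,0)=\Big(\delta\sum_{i=1}^3\frac{\mathcal V_{\Omega_i}[b_i]}{\mu\nu_i},\,0,\,0\Big),
\]
where the $i$th term is a profile in $\zeta_i$. Then $\langle V\rangle=0$, and
\begin{equation}\label{V}
\begin{gathered}
V_m=-\delta\sum_il_i^tb_i\cos\zeta_i+O_\Lambda(\eps\delta),\qquad V_\eta=\delta\sum_il_i^xb_i\cos\zeta_i+O_\Lambda(\eps\delta),\\
V_\tau,\,V_n,\,V_\kappa=O_\Lambda(\delta\mu/\nu).
\end{gathered}
\end{equation}
We look for a zero of the map $\mathcal N$ whose three components are
\begin{equation}\label{N2}
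\frac{\langle g(U_*+V)\rangle-\gamma_*}{\delta^2},\qquad\frac1{\delta^2}\Big(\fint\langle W_\pm(U_*+V)\rangle-e_\pm+8\delta_{q+2}^2\Big).
\end{equation}

The quadratic parts of $g$ and $W_\pm$ at the origin are
\[
g^{(2)}=m^2-\eta^2,\qquad W_\pm^{(2)}=(m\mp\eta)^2+(n\pm\kappa)^2 .
\]
We have $U_*=O_\Lambda(\eps)$, $V=O_\Lambda(\delta)$ and $\langle V\rangle=0$. Taylor's formula thus gives
\[
\langle g(U_*+V)\rangle=g(U_*)+\langle g^{(2)}(V)\rangle+O_\Lambda(\eps\delta^2),
\]
and likewise for $W_\pm$. By \eqref{defect}, \eqref{V} and $\delta_{q+2}=\delta^2$, we obtain $\|\mathcal N-\mathcal N_0\|\le C\eps$, where
\[
\mathcal N_0(X)=\frac12\Big(b_1^2-3b_2^2-3b_3^2,\ \ \fint b_1^2+9b_2^2+b_3^2-16,\ \ \fint b_1^2+b_2^2+9b_3^2-16\Big).
\]
Clearly $\mathcal N_0(X_0)=0$. Subtract the spatial mean of the first component from the other two. Their linearization then involves only $(b_2,b_3)$, with matrix $\left(\begin{smallmatrix}12&4\\4&12\end{smallmatrix}\right)$. Hence $D\mathcal N_0(X_0)$ has an inverse bounded by $C$. For small $\eps$, Lemma \ref{l:fixed} gives a real zero of \eqref{N2}.

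Finally, we define
\[
\theta_{q+1}=\theta_*-\delta\sum_{i=1}^3\frac{(Jb_i\,\cos\zeta_i)^\sharp}{\mu\nu_i},\qquad p_{q+1}=p_*,
\]
and let $U_{q+1}$ be given by \eqref{reynolds}.

\section{Estimate on the perturbation}

We keep the notation of Section \ref{s:aligned}. Put $\gamma'=g(U_*+V)-\gamma_*$, and let $U''$ be $V$ with its last component replaced by $\gamma'$. Because \eqref{N2} vanishes, $\langle\gamma'\rangle=0$. Also $U''=O_\Lambda(\delta)$. Since $g$ does not involve the last two variables, \eqref{wave} gives
\begin{equation}\label{Unew}
U_{q+1}=(U_*+U'')^\sharp+O_{\lambda_{q+1}}(\delta L^{-N}).
\end{equation}

Call a mode $(k,j)$ \emph{principal} if $|k|\le L\lambda_*$ and $0<|j|<L$. For such a mode $j_1+Lj_2+L^2j_3\ne0$. After substitution, its frequency $(K_1,K_2)$ in $(x,y)$ therefore satisfies
\begin{equation}\label{principal}
|K_1|\le L\lambda_*+2L\mu\le3L\mu,\qquad|K_2|\ge\nu-L\lambda_*\ge\nu/2 .
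\end{equation}

\begin{lemma}\label{l:pert}
We have
\begin{gather*}
\|U_{q+1}-U_q\|_{\lambda_{q+1}}+\|\theta_{q+1}-\theta_q\|_{C^1}\le C\delta,\\
\Big\|e_\pm-8\delta_{q+2}^2-\fint W_\pm(U_{q+1})\Big\|_{\lambda_{q+1}}\le CL^{-N}.
\end{gather*}
\end{lemma}

\begin{proof}
The bound on $U_{q+1}-U_q$ follows from \eqref{Ustar} and \eqref{Unew}. The two increments of $\theta$ have $C^1$ norms at most $Cr/\omega$ and $C\delta/\mu$.

By \eqref{Unew}, $W_\pm(U_{q+1})=W_\pm(U_*+V)^\sharp+O_{\lambda_{q+1}}(L^{-N})$. The modes with $j=0$ contribute exactly $e_\pm-8\delta_{q+2}^2$ to the spatial mean, since \eqref{N2} vanishes. The principal modes contribute nothing, by \eqref{principal}. Lemma \ref{l:profile} bounds the rest.
\end{proof}

\section{Estimate on the Reynolds stress}

\begin{proposition}\label{p:stress}
There is a real matrix field $R_{q+1}$ such that $\dv F(U_{q+1})=\dv R_{q+1}$ and
\[
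\|R_{q+1}\|_{\lambda_{q+1}}\le C\big(\delta L^{7-M}+L^{-N}\big).
\]
\end{proposition}

\begin{proof}
Expand $F(U_*+U'')-F(U_*)$. By \eqref{V}, every term with a factor $V_\tau$, $V_n$ or $V_\kappa$ is $O_\Lambda(\delta\mu/\nu)$. Since the pressure is unchanged, this covers the whole second column. What remains is the matrix $(f\,|\,0)$ with first column
\[
f=\begin{pmatrix}\gamma'+p_*V_\eta\\ \tau_*V_\eta+2n_*V_m+\kappa_*\gamma'\end{pmatrix},\qquad\langle f\rangle=0,\qquad f=O_\Lambda(\delta).
\]
Let $f_{\rm p}$ be the sum of the principal modes of $f$. By Lemma \ref{l:profile}, $(f-f_{\rm p})^\sharp=O_{\lambda_{q+1}}(L^{-N})$. Let $f_{\rm c}$ be obtained from $f_{\rm p}$ by multiplying each mode by $K_1/K_2$. Then $\partial_xf_{\rm p}^\sharp=\partial_yf_{\rm c}^\sharp$, and $f_{\rm c}=O_\Lambda(\delta L\mu/\nu)$ by \eqref{principal}. We set
\[
R_{q+1}=R_*+F(U_{q+1})-F(U_*)-(f_{\rm p}^\sharp\,|\,0)+(0\,|\,f_{\rm c}^\sharp).
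\]
The claim follows from \eqref{Rstar}, \eqref{Unew} and \eqref{param}.
\end{proof}

\section{Proof of Proposition \ref{p:main}}

\begin{proof}
{\bf Step 1: Choice of the constants.} We fix $\eps<\frac1{100}$ so small that all arguments of $F,g,W_\pm$ in Sections 4--6 have norm at most $\frac12$, and that Lemma \ref{l:fixed} applies in Sections \ref{s:oblique} and \ref{s:aligned}. Let $C_0$ be the constant of Lemma \ref{l:pert}. Both numbers depend only on $\beta$.

{\bf Step 2: The starting point.} Let $b_\pm=\big(\frac12e_\pm-4\delta_1^2\big)^{1/2}$, and put
\[
\theta_0=-\lambda_0^{-2}\sum_\pm b_\pm(t)\cos\lambda_0(x\pm t),\qquad p_0=0,\qquad R_0=\begin{pmatrix}0&0\\\tau-\kappa&0\end{pmatrix}.
\]
Then $m=\eta=\gamma=0$ and nothing depends on $y$, so \eqref{reynolds} holds. Let $C_e$ denote constants which depend on $\beta$, $\inf e_\pm$ and $\|e_\pm\|_{C^{N+2}}$. Up to errors of size $C_e/\lambda_0$ in $\mathcal A_{\lambda_0}$, we have
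\[
\tau=\kappa=\sum_\pm b_\pm\cos\lambda_0(x\pm t),\qquad n=\sum_\pm\pm b_\pm\cos\lambda_0(x\pm t),
\]
and hence $\fint W_\pm(U_0)=\fint(n\pm\kappa)^2=2b_\pm^2$ up to such errors. Since $\delta_1^4=\lambda_0^{-8\beta}$ and $8\beta<1$, the estimates \eqref{i2} and \eqref{i3} hold at $q=0$ for large $a$. Moreover $\|\cos\lambda_0(x\pm t)\|_{\lambda_0}\le8$. Thus
\[
\|U_0\|_{\lambda_0}\le48\max_\pm\sup b_\pm+C_e/\lambda_0\le\eps/2 .
\]

{\bf Step 3: Proof of \eqref{i1}--\eqref{i4}.} Suppose the stages up to $q$ have been constructed. Lemma \ref{l:pert} gives \eqref{i4}. Hence $\|U_{q+1}\|_{\lambda_{q+1}}\le\eps/2+C_0\sum_{i\ge1}\delta_i\le\eps$ for large $a$. Next, $L^{-N}=\lambda_q^{-2}$ and $\delta_{q+2}=\lambda_q^{-4\beta}$. So Lemma \ref{l:pert} also gives \eqref{i3} at stage $q+1$. Finally, by Proposition \ref{p:stress} and $14\beta+7/M<1$,
\[
\|R_{q+1}\|_{\lambda_{q+1}}\le C\lambda_q^{-2\beta-1+7/M}\le\eps^3\lambda_q^{-16\beta}=\eps^3\delta_{q+2}^4 .
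\]
The conditions on $a$ used here do not depend on $q$.

{\bf Step 4: Dependence on the past.} Every operation in the construction is local in $t$, except $J$, which uses only earlier times. This includes the inverses $T$ in Lemma \ref{l:fixed}. Hence, if two sets of data agree for $t\le t_*$, so do all the iterates in that lemma, and so do their limits. The last assertion follows by induction on $q$.
\end{proof}

\section{Proof of Theorem \ref{t:rigid}}

Since $B\mapsto-B$ is a symmetry, it suffices to treat $z^+$. Decreasing the exponent, we may assume that $\frac14<\alpha<2-\sqrt3$ and that $v,B\in C^{\alpha_1}$ for some $\alpha_1\in(\alpha,\frac13)$. We may also assume that $\fint p=0$. In this section and the appendices, implicit constants may depend on the solution and on fixed cutoffs.

On a torus, let $P_{\le\lambda}$ be the multiplier $\varphi(|k|/\lambda)$, where $\varphi$ is smooth, equals $1$ on $[0,1]$ and vanishes on $[2,\infty)$. Put $P_\lambda=P_{\le\lambda}-P_{\le\lambda/2}$ for dyadic $\lambda\ge1$. For functions of $(t,x,y)\in\T^3$, let $Q_\mu$ be the analogue of $P_{\le\mu}$ acting only in $(t,x)$. We write $\nabla'=(\partial_t,\partial_x)$ and $\{f_1,f_2\}=\partial_xf_1\partial_yf_2-\partial_yf_1\partial_xf_2$.

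\subsection{Local coordinates}
The assertion is local. After a rotation by a multiple of $\pi/2$, we work near a point where $B_1>0$. By \eqref{mhd} there is locally a function $A\in C^{1,\alpha}$ which satisfies $B=\nabla^\perp A$ and \eqref{transport}. The equation $A=-y$ defines $x_2=Y(t,x,y)$ on a small cube $\mathcal Q$, with $Y\in C^{1,\alpha}$ and $Y_y\ge c>0$. We regard $\mathcal Q$ as a subset of $\T^3$.

Let $\psi^+$ be the stream function of $z^+$ from Lemma \ref{l:pressure}. Then $\psi^+-A$ is a stream function of $v$. In the new variables it equals $\Psi=\psi^+(t,x,Y)+y\in C^{1,\alpha}$. By \eqref{transport}, $Y_t=v_2-Y_xv_1=\Psi_x$. So \eqref{compat}--\eqref{divF} hold on $\mathcal Q$.

Integrating $\Psi\,dt+Y\,dx$ on each plane $y=\text{const}$, from a fixed point $(t_0,x_0)$, gives a $C^1$ function of $(t,x,y)$. Its $y$-derivative $S\in C^\alpha$ satisfies
\[
S_x=h,\qquad S_t=-m .
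\]
In the variables $(t,x,y)$, the operators $D_\pm=\partial_t+z^\pm\cdot\nabla$ are $\partial_t+\frac{m\pm1}h\partial_x$. On each plane $y=\text{const}$ we may use $(t,s)=(t,S)$ as $C^1$ coordinates. In them,
\[
D_\pm=\partial_t\pm\partial_s,\qquad h\,dt\,dx=dt\,ds .
\]
We fix $\phi\in C_c^\infty(\mathcal Q)$.

\subsection{Estimate on the pressure across the field}

\begin{lemma}\label{l:aniso}
For all dyadic $\lambda,\mu\ge1$, we have $\|Q_\mu P_\lambda\partial_y(\phi p)\|_\infty\lesssim\mu^\alpha\lambda^{1-3\alpha}$.
\end{lemma}

\begin{proof}
If $\mu\ge\lambda$, this follows from $p\in C^{2\alpha}$, which is part of Lemma \ref{l:pressure}. By \eqref{vertical}, $\partial_y(\phi p)=f_0+\partial_tf_1+\partial_xf_2$ with $f_i\in C^\alpha$. This gives the bound $\mu\lambda^{-\alpha}$, which suffices if $\mu^{1-\alpha}\le\lambda^{1-2\alpha}$. It remains to consider
\begin{equation}\label{range}
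\lambda^{\frac{1-2\alpha}{1-\alpha}}\le\mu\le\lambda .
\end{equation}

Take a ball of radius $\rho$ in $\mathcal Q$. A subscript $0$ denotes the value at its centre. We write $\hat\tau=\tau-\tau_0$, and likewise $\hat n,\hat\kappa,\hat p$. In physical variables $\partial_t\psi^+=\tau+nz_1^+$ and $\nabla\psi^+=(z_2^+,-z_1^+)$, where $z_2^\pm=n+\kappa z_1^\pm$. Hence the increment of $\partial_t\psi^++z_0^-\cdot\nabla\psi^+$ from the centre equals
\[
\hat\tau+(z_1^++z_{1,0}^-)\hat n+z_1^+z_{1,0}^-\hat\kappa .
\]
Since $z_1^\pm=(m\pm1)/h$, Lemma \ref{l:pressure} shows that, on the ball,
\[
w:=h\hat\tau+2m\hat n+(\gamma-1)\hat\kappa-\kappa_0h\hat p=O(\rho^{2\alpha}).
\]
From the second row of \eqref{divF} subtract $\kappa_0$ times the first row. Subtract also the identity $(\tau_0-\kappa_0p_0)(h_x-\kappa_y)+2n_0(m_x+n_y)=0$. The result is
\begin{equation}\label{normal}
\partial_xw+\partial_y\big[(1+\kappa_0^2)p+\kappa_0\hat\kappa\hat p-(\hat\tau\hat\kappa-\hat n^2)\big]=0 .
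\end{equation}

Let $\hat\Psi,\hat Y$ be $\Psi,Y$ minus their first order Taylor polynomials at the centre. Since $\hat\Psi_x=\hat Y_t$, we have in distributions
\[
\hat\tau\hat\kappa-\hat n^2=\partial_t\partial_x(\hat\Psi\hat Y)-\tfrac12\partial_t^2(\hat Y^2)-\tfrac12\partial_x^2(\hat\Psi^2).
\]
The $y$-derivatives of $\hat\Psi\hat Y$, $\hat Y^2$ and $\hat\Psi^2$ are $O(\rho^{1+2\alpha})$. Also $\hat\kappa\hat p=O(\rho^{3\alpha})$. Testing \eqref{normal} with a smooth $\Gamma$ supported in the ball, we get
\[
\Big|\int p\,\partial_y\Gamma\Big|\lesssim\rho^{2\alpha-1}\sum_{i=0}^2\rho^i\|(\nabla')^i\Gamma\|_{L^1}+\rho^{3\alpha}\|\partial_y\Gamma\|_{L^1}.
\]
By a partition of unity at scale $\rho$, the same bound holds with $\phi p$ in place of $p$, for all $\Gamma\in C^\infty(\T^3)$ and all $\rho\le1$. Let $\Gamma$ be a translate of the kernel of $Q_\mu P_\lambda$. Then
\[
\|Q_\mu P_\lambda\partial_y(\phi p)\|_\infty\lesssim\rho^{2\alpha-1}+\lambda\rho^{3\alpha}\qquad\text{for }\rho\le1/\mu .
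\]

Define $\rho$ by $\rho^{2\alpha-1}=\mu^\alpha\lambda^{1-3\alpha}$. Then $\rho\le1/\mu$, since $\mu\le\lambda$. The second term is at most the first if $\lambda\le\rho^{-1-\alpha}$. By \eqref{range}, this holds provided that
\[
(1+\alpha)(1-3\alpha+\alpha^2)\ge(1-\alpha)(1-2\alpha).
\]
The difference of the two sides is $\alpha(1-4\alpha+\alpha^2)$, which is positive for $\alpha<2-\sqrt3$.
\end{proof}

\subsection{Averaging along the flux surfaces}
Let $\varrho\in C_c^\infty((-1,1)^2)$ be even with integral one. For small $\ell$ put $\varrho_\ell=\ell^{-2}\varrho(\cdot/\ell)$ and $\varrho_\ell^\pm=(\partial_t\pm\partial_s)\varrho_\ell$. Let $*$ denote convolution in $(t,s)$ at fixed $y$, and let $X=(x,Y)$ be the physical position. Since $D_+X=z^+$, near the support of $\phi$ we have
\[
\bar z:=\varrho_\ell*z^+=\varrho_\ell^+*X=\iint\varrho^+_\ell(t-t',S-S')\,X'h'\,dt'dx' .
\]
Here a prime on a function denotes its value at $(t',x',y)$.

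The function $\bar z$ is only H\"older continuous in $y$. To use it as a test function, we mollify $Y$ and $S$ in $(t,x,y)$ at a scale $r\ll\ell$. The results $Y^r,S^r$ still satisfy $S^r_x=Y^r_y\ge c$, and we define $\bar z^r$ from them by the same integral. For fixed $\ell$, the functions $\bar z^r$ and $\nabla'\bar z^r$ converge uniformly to $\bar z$ and $\nabla'\bar z$ as $r\to0$. Moreover $|\partial_y\bar z^r|\le C_\ell r^{\alpha-1}$.

\begin{lemma}\label{l:div}
Let $\Xi^r=\{\bar z_1^r,Y^r\}+\partial_y\bar z_2^r$. Then, uniformly in $r$,
\[
\Big|\int\phi p\,\Xi^r\,dt\,dx\,dy\Big|\lesssim\ell^{4\alpha-1}\log(1/\ell).
\]
\end{lemma}

\begin{proof}
We drop the superscript $r$. As a function of $(t,s,y)$, the position satisfies $X_s=(1,\kappa)/h$ and $X_y=(0,h)-S_yX_s$. In the variables $(t,x,y)$ we have
\[
\partial_x\bar z=h\,\varrho_\ell^+*X_s,\qquad\partial_y\bar z=\varrho_\ell^+*X_y+S_y\,\varrho_\ell^+*X_s .
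\]
Therefore
\[
\Xi=\iint\varrho^+_\ell(t-t',S-S')\big[h^2+h'^2-(S_y-S_y')(\kappa-\kappa')\big]dt'dx' .
\]
Since $\iint\varrho_\ell^+h'\,dt'dx'=0$, we may replace $h^2+h'^2$ by $(h-h')^2$.

Put $\sigma=(t-t',x-x')$ and $\delta_\sigma f=f(t,x,y)-f(t-\sigma_1,x-\sigma_2,y)$. The square bracket is now $\{\delta_\sigma S,\delta_\sigma Y\}$. It is symmetric under the exchange of $(t,x)$ and $(t',x')$, whereas $\varrho_\ell^+$ is odd. Symmetrizing as in \cite{DR}, we get
\[
\int\phi p\,\Xi=\frac12\int_{|\sigma|\lesssim\ell}\int\delta_\sigma(\phi p)\,\varrho_\ell^+(\sigma_1,\delta_\sigma S)\,\{\delta_\sigma S,\delta_\sigma Y\}\,dt\,dx\,dy\,d\sigma .
\]
Let $\mathcal K(t,s)=\int_{-\infty}^s\varrho_1^+(t,s')\,ds'$. Take $\phi_1\in C_c^\infty(\mathcal Q)$ equal to $1$ near the support of $\phi$, and set
\[
f=\delta_\sigma(\phi p),\qquad Z=\phi_1\delta_\sigma Y,\qquad G=\phi_1\mathcal K(\sigma_1/\ell,\delta_\sigma S/\ell).
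\]
The inner integral equals $\ell^{-2}\int f\{G,Z\}$.

It remains to check the hypotheses of Lemma \ref{l:tri}. Those on $f$ follow from $p\in C^{2\alpha}$ and Lemma \ref{l:aniso}. Those on $Z$ follow from the bound on $Y$ in $C^{1,\alpha}$. Finally, $\nabla'S$ is bounded in $C^\alpha$. Hence so are $\delta_\sigma S/\ell$ and $\nabla'\delta_\sigma S$, and $|\nabla'\delta_\sigma S|\lesssim\ell^\alpha$. This gives the hypotheses on $G$.
\end{proof}

\subsection{Conclusion}
For vector fields $u\in C^1_c(\mathcal Q)$, the equation for $z^+$ reads
\[
\int hz^+\cdot D_-u+\int p\big(\{u_1,Y\}+\partial_yu_2\big)=0 .
\]
Take $u=\phi\bar z^r$. The pressure term becomes
\[
\int p\big(\bar z_1^r\{\phi,Y\}+\bar z^r_2\phi_y\big)+\int\phi p\,\Xi^r+\int\phi p\,\{\bar z_1^r,Y-Y^r\}.
\]
In the last integral, split $\phi p$ into its mollification $(\phi p)^r$ and a remainder of size $r^{2\alpha}$. The remainder contributes at most $C_\ell r^{2\alpha}r^{\alpha-1}r^\alpha$. The mollification contributes $\int(Y-Y^r)\{(\phi p)^r,\bar z_1^r\}$, which is at most $C_\ell r^{1+\alpha}r^{2\alpha-1}r^{\alpha-1}$. Both bounds equal $C_\ell r^{4\alpha-1}$. Letting $r\to0$ and using Lemma \ref{l:div}, we find
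\begin{equation}\label{almost}
\Big|\int hz^+\cdot D_-(\phi\bar z)+\int p\big(\bar z_1\{\phi,Y\}+\bar z_2\phi_y\big)\Big|\lesssim\ell^{4\alpha-1}\log(1/\ell).
\end{equation}

Now let $\ell\to0$, so that $\bar z\to z^+$ uniformly. Write $\xi=(t,s)$. The kernel $\varrho_\ell^-$ is odd, and $\int\xi\varrho^-_\ell(\xi)\,d\xi=-(1,-1)$. Since $\phi$ is $C^1$ in $\xi$ and $z^+$ is continuous,
\begin{align*}
\int h\phi\,z^+\cdot D_-\bar z&=\frac12\iiint\big(\phi(\xi)-\phi(\xi')\big)\,z^+(\xi)\cdot z^+(\xi')\,\varrho_\ell^-(\xi-\xi')\,d\xi\,d\xi'dy\\
&\longrightarrow-\frac12\int h|z^+|^2D_-\phi .
\end{align*}
Hence \eqref{almost} becomes, in physical variables,
\[
\int\frac{|z^+|^2}2\big(\partial_t\phi+z^-\cdot\nabla\phi\big)+p\,z^+\cdot\nabla\phi=0 .
\]
By density this holds for all $\phi\in C^1_c(\mathcal Q)$, which proves \eqref{local}. \qed

\appendix

\section{Estimate for the pressure}

For the Euler equations the pressure is known to be twice as regular as the velocity \cite{Is2,CD}. We need the following variant. Let $z^\pm\in C^{\alpha_1}([0,1]\times\T^2)$ come from a weak solution with $\fint p=0$, and let $0<\alpha<\alpha_1<\frac12$. Write $z^+=\nabla^\perp\psi^+$, where $\psi^+$ is a time-independent linear function plus a periodic function of zero mean.

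\begin{lemma}\label{l:pressure}
In space and time, $p\in C^{2\alpha}$ and $\psi^+\in C^{1,\alpha}$. Let $z_0^-$ be the value of $z^-$ at a space-time point. Then the oscillation of $\partial_t\psi^++z_0^-\cdot\nabla\psi^+$ on the ball of radius $\rho$ about that point is $O(\rho^{2\alpha})$.
\end{lemma}

\begin{proof}
Here the projections act on $\T^2$, and we indicate them by subscripts. Write $z^\pm_\lambda=\nabla^\perp\psi_\lambda^\pm$. By the equation, $\|\partial_t^i\nabla^j\psi^\pm_\lambda\|_\infty\lesssim\lambda^{i+j-1-\alpha_1}$ for $i=0,1$ and $j\ge0$. Both fields are divergence free, so
\[
\dv(z^+\otimes z^-)=\sum_\lambda\big(z^-_{\le\lambda}\cdot\nabla z^+_\lambda+z^-_\lambda\cdot\nabla z^+_{\le\lambda/2}\big)=\nabla^\perp T-\dv\sum_\lambda E_\lambda,
\]
where
\[
T=\sum_\lambda z^-_{\le\lambda}\cdot\nabla\psi^+_\lambda,\qquad(E_\lambda)_{ij}=\psi_\lambda^+\,\partial_i^\perp z^-_{\le\lambda,j}+\psi^-_\lambda\,\partial_j^\perp z^+_{\le\lambda/2,i}.
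\]
Thus $\nabla^\perp(\partial_t\psi^++T)+\nabla p=\dv\sum E_\lambda$. Both $p$ and $\partial_t\psi^++T$ have zero mean, so both are multipliers of order zero applied to $\sum E_\lambda$.

The field $E_\lambda$ has frequencies $\lesssim\lambda$, and $\|E_\lambda\|_\infty+\lambda^{-1}\|\nabla_{t,x}E_\lambda\|_\infty\lesssim\lambda^{-2\alpha_1}$. The multipliers cost at most a factor $\log(2\lambda)$ in these bounds. Hence $p$ and $\partial_t\psi^++T$ belong to $C^{2\alpha}$. Since $T\in C^\alpha$, we get $\psi^+\in C^{1,\alpha}$.

Up to a constant, $T-z_0^-\cdot\nabla\psi^+=\sum T_\lambda$, where $T_\lambda=(z^-_{\le\lambda}-z^-_0)\cdot\nabla\psi_\lambda^+$. On the ball,
\[
|T_\lambda|+\lambda^{-1}|\nabla_{t,x}T_\lambda|\lesssim(\rho^\alpha+\lambda^{-\alpha})\lambda^{-\alpha}.
\]
Use the gradient bound for $\lambda\le1/\rho$ and the uniform bound for $\lambda>1/\rho$. Summing gives an oscillation $O(\rho^{2\alpha})$.
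\end{proof}

\section{A trilinear estimate}

\begin{lemma}\label{l:tri}
Let $\frac14<\alpha<\frac13$ and $0<\ell\le\frac1{32}$. Let $f,Z,G$ be functions on $\T^3$, with $Z$ and $G$ smooth, such that
\begin{gather*}
\|f\|_\infty\lesssim\ell^{2\alpha},\qquad\|f\|_{C^{2\alpha}}\lesssim1,\qquad\|Q_\mu P_\lambda f_y\|_\infty\lesssim\mu^\alpha\lambda^{1-3\alpha}\quad\text{for all }\mu,\lambda,\\
\|\nabla Z\|_\infty\lesssim\ell^\alpha,\qquad\|Z\|_{C^{1,\alpha}}\lesssim1,\\
\|G\|_{C^\alpha}\lesssim1,\qquad\|\nabla'G\|_\infty\lesssim\ell^{\alpha-1},\qquad\|\nabla'G\|_{C^\alpha}\lesssim\ell^{-1}.
\end{gather*}
Then $|\int f\{G,Z\}|\lesssim\ell^{4\alpha-1}\log(1/\ell)$.
\end{lemma}

\begin{proof}
The term $fG_xZ_y$ is $O(\ell^{4\alpha-1})$ pointwise. So is the part of $fZ_xG_y$ which comes from the blocks $G_\lambda=P_\lambda G$ with $\lambda\le1/\ell$. It suffices to prove that
\[
\Big|\int fZ_x\partial_yG_\lambda\Big|\lesssim\lambda^{1-4\alpha}\log\lambda\qquad\text{for }\lambda>1/\ell .
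\]
Write $f=f^{\rm lo}+f^{\rm hi}$ with $f^{\rm lo}=P_{\le\lambda/16}f$, and split $Z$ in the same way. The term with $f^{\rm lo}Z^{\rm lo}_x$ vanishes, by the frequency supports. The term with $f^{\rm hi}Z_x^{\rm hi}$ is $O(\lambda^{-2\alpha}\lambda^{-\alpha}\lambda^{1-\alpha})$.

For $f^{\rm lo}Z_x^{\rm hi}$ we integrate by parts in $x$. This gives the bound
\[
\lambda^{-1-\alpha}\big(\lambda^{1-2\alpha}\lambda^{1-\alpha}+\ell^{2\alpha}\ell^{-1}\lambda^{1-\alpha}\big)\lesssim\lambda^{1-4\alpha}.
\]

In the term with $f^{\rm hi}Z_x^{\rm lo}$, only the blocks $P_{\lambda'}f$ with $\lambda/8\le\lambda'\le4\lambda$ contribute. We integrate by parts in $y$. If the derivative falls on $Z_x^{\rm lo}$, the result is $O(\lambda^{-2\alpha}\lambda^{1-\alpha}\lambda^{-\alpha})$. We are left with $\int H\,P_{\lambda'}f_y$, where $H=Z^{\rm lo}_xG_\lambda$.

We have $\|G_\lambda\|_\infty\lesssim\lambda^{-\alpha}$ and $\|\nabla'G_\lambda\|_\infty\lesssim\lambda^{-\alpha}/\ell$. So the $C^\alpha$ norm of $G_\lambda$ in $(t,x)$ is $O(\lambda^{-\alpha}\ell^{-\alpha})$, uniformly in $y$. Since $\|Z_x^{\rm lo}\|_\infty\lesssim\ell^\alpha$, the same norm of $H$ is $O(\lambda^{-\alpha})$. Therefore $H=\sum_{\mu\le4\lambda}H_\mu$, with $H_\mu=Q_{2\mu}H_\mu$ and $\|H_\mu\|_\infty\lesssim\lambda^{-\alpha}\mu^{-\alpha}$. By the third hypothesis on $f$, each of these $O(\log\lambda)$ terms contributes $O(\lambda^{1-4\alpha})$.
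\end{proof}

\end{document}
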